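\documentclass[12pt]{article}
\usepackage[a4paper, total={6.2in, 9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Gap}{\mathsf{Gap}}
\newcommand{\Isl}{\mathsf{Isl}}

\title{Strict inequalities for the edge exponents of planar oriented percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We improve Durrett's inequality for the right edge of oriented bond percolation on the square lattice by a polynomial factor near the critical point. This has two consequences. First, the critical edge is superdiffusive: its variance at time $n$ is at least $n^{1+c}$, and the width of the critical cluster is at least $n^{1/2+c}$. The best lower bound on the width that we know of in the literature is of order $n^{2/5}$, and is due to Duminil-Copin, Tassion and Teixeira. Second, the edge speed is at least $(p-p_c)^{1-c}$, which improves Durrett's linear bound. The proofs obtain a constant gain from every scale, as Radhakrishnan and Tassion did for arm events.
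\end{abstract}

\section*{Introduction}

We work on the lattice $\LL=\{(x,t)\in\Z^2: x+t\text{ even}\}$, with an oriented edge from each site $(x,t)$ to each of $(x\pm1,t+1)$. Under $\p_p$, the edges are open independently with probability $p$. Paths follow the orientation, and the second coordinate is called time. Let $p_c\in(0,1)$ be the threshold for the existence of an infinite open path.

For $A\subset2\Z$, let $\xi^A_t$ be the set of $x$ such that an open path leads from $A\times\{0\}$ to $(x,t)$. We omit the superscript when $A=\{0,-2,-4,\dots\}$, and we call $r_t=\max\xi_t$ the \emph{right edge}.

Let $V(m,n)$ and $H(m,n)$ be the probabilities, at $p_c$, that $[0,m]\times[0,n]$ contains an open path from bottom to top and from left to right, respectively. Duminil-Copin, Tassion and Teixeira \cite[Theorem 1.3]{DTT} proved the following box-crossing property. There are $c_1>0$ and positive integers $w_n$ such that, for all large $n$,
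\begin{equation}\label{eq:bcp}
\begin{aligned}
c_1&\le H(3w_n,n)\le H(w_n,3n)\le1-c_1,\\
c_1&\le V(w_n,3n)\le V(3w_n,n)\le1-c_1.
\end{aligned}
\end{equation}
They identified $w_n$ with the typical width of a critical cluster conditioned to reach time $n$, and showed that $\varepsilon n^{2/5}\le w_n\le n^{1-\varepsilon}$ for some $\varepsilon>0$.

A basic tool for the edge is Durrett's inequality \cite{D80,D84}. If $A\subset2\Z$ is infinite and bounded above, and $x>\max A$ is even, then
\begin{equation}\label{eq:durrett}
\E_p\big[\max\xi_t^{A\cup\{x\}}-\max\xi_t^A\big]\ge2.
\end{equation}
Using it once at each time step gives $\Var_p(r_n)\ge4p(1-p)n$ (see Proposition~\ref{prop:edge}), so the edge fluctuates at least as much as a random walk. We show that at $p_c$ it fluctuates polynomially more.

\begin{theorem}\label{thm:var}
There is a constant $c>0$ such that, for all large $n$,
\[
\Var_{p_c}(r_n)\ge n^{1+c}\qquad\text{and}\qquad w_n\ge n^{1/2+c}.
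\]
\end{theorem}

\begin{remark}
Series expansions \cite{Jensen} predict $w_n\approx n^{0.6326}$. In the language of physics, Theorem~\ref{thm:var} is the strict inequality $z<2$ for the dynamic exponent of directed percolation in $1+1$ dimensions, where $2$ is the mean-field value. To our knowledge this was open, and so was the weaker statement $w_n/\sqrt n\to\infty$. Our constant $c$ is very small. We neither approach the predicted exponent nor prove that an exponent exists.
\end{remark}

\begin{remark}
Theorem~\ref{thm:var} and Lemma~\ref{lem:boxes} below imply that the critical process confined to $[0,m]$ has mean lifetime $O(m^{2-c})$ for some $c>0$. Indeed, there is an even $n=O(m^{2-c})$ with $w_{n/2}\ge m$, and every time interval of length $n$ then kills the process with probability bounded below. This lifetime was studied for the contact process by Durrett, Schonmann and Tanaka \cite{DST}, who located it between $m$ and $m^4$. The bound of \cite{DTT} gives $O(m^{5/2})$.
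\end{remark}

The second theorem concerns the \emph{edge speed}. We use the following facts from \cite{D84}:
\begin{equation}\label{eq:speed}
\alpha(p):=\lim_{n\to\infty}\frac{\E_p[r_n]}n=\inf_{n\ge1}\frac{\E_p[r_n]}n,\qquad \alpha(p_c)=0.
\end{equation}
In particular, $\E_p[r_n]\ge0$ for $p\ge p_c$. Durrett deduced from \eqref{eq:durrett} that $\alpha(p)$ grows at least linearly in $p-p_c$. This bound is not sharp either.

\begin{theorem}\label{thm:speed}
There is a constant $c>0$ such that, for all $p\in(p_c,p_c+c)$,
\[
\alpha(p)\ge(p-p_c)^{1-c}\qquad\text{and}\qquad\limsup_{n\to\infty}\frac{\Var_p(r_n)}n\ge(p-p_c)^{-c}.
\]
\end{theorem}

\begin{remark}
The predicted exponent of $\alpha$ is about $0.637$ \cite{Jensen}. Above the critical point the edge obeys a central limit theorem, proved by Galves and Presutti \cite{GP} for the contact process and by Kuczek \cite{Kuczek} for oriented percolation. The second inequality says that the diffusivity blows up polynomially as $p\downarrow p_c$.
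\end{remark}

In seeking a gain scale by scale we follow Radhakrishnan and Tassion \cite{RT}, who improved the Harris--FKG and Reimer inequalities for arm events by polynomial factors. They interpolate between two coupled configurations, express the error in terms of sites that are pivotal in both, and obtain a constant gain from every scale. Their geometric inputs are arm separation and the stability of the four-arm event under noise. We have neither for oriented percolation. Our argument rests on a martingale decomposition and has two steps.

First, we switch the noise on one row at a time. The pivotal term then becomes a statistic of two independent copies of $\xi$: it counts the ways in which one copy can be slid into the gaps of the other so that they touch at a single point. Inequality \eqref{eq:durrett} counts only the position in which the two tips touch. Second, we average over time, which allows a drift argument to replace arm separation. Each scale then multiplies our lower bound on the count by a constant larger than one.

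\begin{remark}
Creating extra pivotal points at every scale to obtain a strict inequality goes back to Kesten and Zhang \cite{KZ}; see also Beffara and Nolin \cite{BN}. A microscopic form of the drift argument underlies the construction of an invariant measure for the process seen from its edge \cite{D84,CDS}.
\end{remark}

\section{Quantitative inequalities for the edge}

In this section $p\in(0,1)$ is arbitrary, and we drop it from the notation when possible.

\subsection{Notation}

\emph{Row $s$} is the set $E_s$ of edges from time $s$ to time $s+1$. For a function $f$ of the configuration $\omega$, let $\nabla_ef(\omega)$ be its value with $e$ open minus its value with $e$ closed.

Let $S,S'\subset\Z$ be non-empty and bounded above. The \emph{depths} of $S$ are the positive integers $u$ such that $\max S-u\in S$. Define
\[
D(S,S')=\#\{z\in S': z+u\notin S'\text{ for every depth $u$ of $S$}\}.
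\]
The point $z=\max S'$ is always counted, so $D\ge1$. Adding points to $S$ below its maximum can only decrease $D$.

Let $\xi'$ be an independent copy of $\xi$, and put $\xi_s^+=\xi_s+\{-1,1\}$. The central quantity of the paper is
\[
d_p(s,t)=\E_p\big[D(\xi_s^+,\xi'_t)\big].
\]

\subsection{Quantitative Durrett inequality}

\begin{proposition}\label{prop:durrett}
Let $A\subset2\Z$ be infinite and bounded above, and let $x>\max A$ be even. For every $t\ge0$,
\[
\E\big[\max\xi_t^{A\cup\{x\}}-\max\xi_t^A\big]=2\,\E\big[D(A\cup\{x\},\xi_t)\big].
\]
\end{proposition}

\begin{proof}
For $y\equiv t$ modulo $2$, let $\Xi_y$ be the set of $a$ such that an open path leads from $(a,0)$ to $[y,\infty)\times\{t\}$. The left-hand side equals
\[
2\sum_y\p[x\in\Xi_y,\ A\cap\Xi_y=\emptyset].
\]
The map $(a,s)\mapsto(y-a,t-s)$ preserves $\LL$ and reverses the edges, so $\Xi_y$ has the law of $y-\xi_t$. With $z=y-x$, the summand is the probability that $z\in\xi_t$ and that $z+(x-a)\notin\xi_t$ for all $a\in A$. Summing over $z$ gives the result.
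\end{proof}

\subsection{Interpolating row by row}

For $s\ge0$ and $\theta\in[0,1]$, let $\omega^{s,\theta}$ be obtained from $\omega$ as follows. Keep the rows before $s$, resample each edge of row $s$ independently with probability $\theta$, and resample all later rows.

The next lemma is the interpolation formula of \cite[Section 1]{RT}, taken along a different path in the space of noise parameters. Along this path it is a form of the usual martingale decomposition.

\begin{lemma}\label{lem:interp}
If $f$ and $g$ depend on finitely many edges, all in rows $s\ge0$, then
\[
\Cov(f,g)=p(1-p)\sum_{s\ge0}\int_0^1\sum_{e\in E_s}\E\big[\nabla_ef(\omega)\,\nabla_eg(\omega^{s,\theta})\big]\,d\theta.
\]
\end{lemma}

\begin{proof}
Let $\omega'$ be obtained by resampling each edge $e$ with its own probability $\theta_e$. Then $\E[f(\omega)g(\omega')]$ is affine in each $\theta_e$. Comparing $\theta_e=0$ with $\theta_e=1$ gives
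\[
\frac{\partial}{\partial\theta_e}\E[f(\omega)g(\omega')]=-p(1-p)\,\E[\nabla_ef(\omega)\nabla_eg(\omega')].
\]
Raise the parameters from $0$ to $1$ one row at a time, starting with the last relevant row. The expectation moves from $\E[fg]$ to $\E[f]\E[g]$, and the chain rule gives the formula.
\end{proof}

\subsection{Variance and speed}

\begin{proposition}\label{prop:edge}
For every $k\ge1$ and $0<p_0<p<1$,
\begin{align}
\Var_p(r_k)&\ge4p(1-p)\sum_{s+t=k-1}d_p(s,t)^2,\label{eq:varlow}\\
\E_p[r_k]-\E_{p_0}[r_k]&\ge2\int_{p_0}^p\sum_{s+t=k-1}d_{p'}(s,t)\,dp',\label{eq:speedlow}
\end{align}
where the sums are over $s,t\ge0$.
\end{proposition}

\begin{proof}
Each event $\{r_k\ge y\}$ is increasing and depends on finitely many edges, and $r_k$ is square integrable. Apply Lemma~\ref{lem:interp} to the indicators of two such events and sum over both thresholds. All terms are non-negative, so we obtain the formula of the lemma for $f=g=r_k$. Russo's formula, integrated and summed over $y$, gives in the same way
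\[
\E_p[r_k]-\E_{p_0}[r_k]=\int_{p_0}^p\sum_e\E_{p'}[\nabla_er_k]\,dp'.
\]

In row $s<k$ we keep only the edge $e_s$ from $(r_s,s)$ to $(r_s+1,s+1)$, which is determined by the earlier rows. Let $A$ be the set reached at time $s+1$ when $e_s$ is closed. Opening $e_s$ adds the point $x=r_s+1>\max A$. The set $A\cup\{x\}$ is contained in $\xi_s^+$ and has the same maximum. With $t=k-1-s$, Proposition~\ref{prop:durrett} therefore gives
\[
\E[\nabla_{e_s}r_k\mid\text{rows}\le s]\ge2Z_s,\qquad\text{where }Z_s=\E[D(\xi_s^+,\xi'_t)\mid\xi_s].
\]
Since $\E[Z_s]=d_p(s,t)$, this proves \eqref{eq:speedlow}.

The configurations $\omega$ and $\omega^{s,\theta}$ have the same $e_s$ and the same $Z_s$, and their rows after $s$ are independent. Hence
\[
\E\big[\nabla_{e_s}r_k(\omega)\,\nabla_{e_s}r_k(\omega^{s,\theta})\big]\ge4\E[Z_s^2]\ge4d_p(s,t)^2,
\]
which proves \eqref{eq:varlow}.
\end{proof}

\section{Strict inequalities for the edge exponents}

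\subsection{Notation and background}

The symbol $\gtrsim$ denotes an inequality up to a positive absolute constant. For even $n$, put $v_n=w_{n/2}$. Fix an even $n_0\ge4$ such that $p_c+1/n_0<1$ and \eqref{eq:bcp} holds for all indices at least $n_0/2$. Call $(n,p)$ \emph{admissible} if
\[
n\ge n_0\text{ is even}\qquad\text{and}\qquad p_c\le p\le p_c+1/n.
\]
Admissibility is preserved when $n$ is replaced by a smaller even integer that is at least $n_0$.

An interval $[a,b]$ is \emph{crossed vertically during} $[s,t]$ if the box $[a,b]\times[s,t]$ contains an open path from bottom to top. It is \emph{crossed horizontally} if the box contains an open path joining its left and right sides, in either direction. Boxes with disjoint interiors have no edge in common. We often use planarity in the following form: two paths whose left-right order changes must share a site.

The next two lemmas are routine consequences of \eqref{eq:bcp}. They are proved in Appendix~\ref{app}.

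\begin{lemma}\label{lem:boxes}
For every integer $\lambda\ge1$ there is $c(\lambda)>0$ such that, for all admissible $(n,p)$ and all $a,s\in\Z$, each of the following events has probability at least $c(\lambda)$:
\begin{enumerate}
\item $[a,a+v_n]$ is crossed vertically during $[s,s+\lambda n]$;
\item $[a,a+v_n]$ is not crossed horizontally during $[s,s+\lambda n]$;
\item $[a,a+3v_n]$ is crossed from left to right during $[s,s+n]$;
\item $[a,a+\lambda v_n]$ is not crossed vertically during $[s,s+n]$.
\end{enumerate}
\end{lemma}

Let $Y_n(a,s)$ be the largest $y$ such that $[a,a+y]$ is crossed from left to right during $[s,s+n]$, with $Y_n(a,s)=0$ if there is none.

\begin{lemma}\label{lem:widths}
There are absolute constants $a_0$ and $a_1\ge2a_0$ such that the following statements hold for all even $n\ge n_0$.
\begin{enumerate}
\item[(a)] If $(n,p)$ is admissible, then $\E_p[Y_n(a,s)^2]\le a_0^2v_n^2$ for all $a,s\in\Z$.
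\item[(b)] For every integer $q\ge1$, we have $2v_{qn}\le a_1qv_n$.
\item[(c)] For every $\lambda$, we have $v_{Ln}\ge\lambda v_n$ for all integers $L\ge L_0(\lambda)$.
\item[(d)] We have $\Var_{p_c}(r_k)\gtrsim v_n^2$ for $k\in\{n,n+1\}$, and $\E_{p_c}[r_k^2]\le C(\lambda)v_n^2$ for $k\le\lambda n$.
\end{enumerate}
The constants $L_0(\lambda)$ and $C(\lambda)$ do not depend on $n$.
\end{lemma}

\subsection{Superdiffusivity at the critical point}

Both theorems rest on the following improvement of the bound $d_p\ge1$. Its proof occupies Sections~\ref{sec:thick} to~\ref{sec:main}.

\begin{lemma}\label{lem:main}
There are absolute constants $\kappa>0$ and $\Lambda<\infty$ such that, for all admissible $(n,p)$ and all integers $N\ge2\Lambda n$,
\[
\frac1{N^2}\sum_{0\le s,t<N}d_p(s,t)\gtrsim n^\kappa.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:var}]
Sum \eqref{eq:varlow} over $k<2N$, and use the Cauchy--Schwarz inequality and Lemma~\ref{lem:main}. For admissible $(n,p)$ and $N\ge2\Lambda n$, we get
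\begin{equation}\label{eq:varsum}
\sum_{k<2N}\Var_p(r_k)\gtrsim\sum_{0\le s,t<N}d_p(s,t)^2\gtrsim N^2n^{2\kappa}.
\end{equation}
Take $p=p_c$ and $N=2\Lambda n$. By Lemma~\ref{lem:widths}(d), the left-hand side is at most a constant times $Nv_n^2$. Thus $v_n^2\gtrsim n^{1+2\kappa}$. The theorem follows from $w_n=v_{2n}$ and the lower bound in Lemma~\ref{lem:widths}(d).
\end{proof}

\subsection{The edge near the critical point}

\begin{proof}[Proof of Theorem~\ref{thm:speed}]
Let $0<p-p_c\le1/n_0$, and let $n$ be the largest even integer not exceeding $1/(p-p_c)$. Then $(n,p')$ is admissible for all $p'\in[p_c,p]$. By \eqref{eq:speedlow} and Lemma~\ref{lem:main}, for large $N$,
\[
\frac1{N^2}\sum_{k<2N}\big(\E_p[r_k]-\E_{p_c}[r_k]\big)\gtrsim(p-p_c)n^\kappa.
\]
By \eqref{eq:speed}, the left-hand side tends to $2\alpha(p)$ as $N\to\infty$. Hence $\alpha(p)\gtrsim(p-p_c)^{1-\kappa}$. Letting $N\to\infty$ in \eqref{eq:varsum} gives $\limsup_k\Var_p(r_k)/k\gtrsim(p-p_c)^{-2\kappa}$. Choosing $c$ small enough absorbs the constants.
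\end{proof}

\subsection{Thick sets}\label{sec:thick}

Crossing estimates let us steer the process only if the particles near its edge have a fair chance of surviving. We show that this is so at a positive fraction of times, for as long as the edge does not retreat quickly.

Fix an integer $a_2\ge4(2a_0+a_1)$. Let $(n,p)$ be admissible. A non-empty set $A\subset2\Z$, bounded above, is \emph{$n$-thick} if
\[
\p_p\big[\max\xi_n^A\ge\max A-a_2v_n\big]\ge\tfrac14,
\]
where $\max\emptyset=-\infty$. The definition extends to sets of sites at any time by translation.

\begin{lemma}\label{lem:drift}
Let $(n,p)$ be admissible, let $A\subset2\Z$ be non-empty and bounded above, and let $q\ge1$. Outside an event of probability at most $5/q$, the following implication holds. If
\[
\max\xi^A_{qn}\ge\max A-a_1qv_n,
\]
then at least $q/4$ of the sets $\xi^A_{in}$, $0\le i<q$, are $n$-thick.
\end{lemma}

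\begin{proof}
Write $v=v_n$, $X_i=\max\xi^A_{in}$ and $\Delta_i=X_{i+1}-X_i$, with $\Delta_i=0$ if $\xi^A_{in}$ is empty. While the process is alive, $\Delta_i\le Y_n(X_i,in)$. So, given the past, the positive part $\Delta_i^+$ has mean at most $a_0v$ and variance at most $a_0^2v^2$. Chebyshev's inequality for martingales shows that, outside an event of probability $1/q$,
\begin{equation}\label{eq:advance}
\sum_{i<q}\Delta_i^+\le2a_0qv.
\end{equation}

Call step $i$ \emph{good} if $\Delta_i\ge-a_2v$, and \emph{thin} if $\xi^A_{in}$ is non-empty and not $n$-thick. Given the past, a thin step is good with probability less than $1/4$. By Chebyshev's inequality again, outside an event of probability $4/q$, at most $q/2$ steps are both thin and good.

Suppose that both bounds hold and that $X_q-X_0\ge-a_1qv$. Then the process is alive throughout. By \eqref{eq:advance}, the negative parts of the $\Delta_i$ add up to at most $(2a_0+a_1)qv$. By the choice of $a_2$, at least $3q/4$ steps are good. At least $q/4$ of these are not thin.
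\end{proof}

Thickness can be witnessed locally. Let $A$ be $n$-thick with maximum $\rho$, and let $K>a_2$ be an integer. Consider a path from $A$ that ends at time $n$ in $[\rho-a_2v_n,\infty)$. If it is not contained in $[\rho-Kv_n,\rho+Kv_n]$, then it crosses horizontally either $[\rho-Kv_n,\rho-a_2v_n]$ or $[\rho,\rho+Kv_n]$. By Lemma~\ref{lem:boxes} and independence, such a crossing exists with probability at most $2(1-c(1))^{K-a_2}$. We may therefore fix an absolute constant $K$ such that, for every $n$-thick $A$,
\begin{equation}\label{eq:local}
\p_p\big[\text{an open path in $[\rho-Kv_n,\rho+Kv_n]$ joins $A$ to time $n$}\big]\ge\tfrac18.
\end{equation}
From now on, we set
\[
T=2K+42,\qquad\Lambda=2K+50.
\]

\subsection{Splitting the edge}\label{sec:split}

Let $(n,p)$ be admissible, let $v=v_n$ and let $M\in\{20,40\}$. Let $A$ be non-empty and bounded above. Shift the horizontal coordinate so that $\max A=-(K+1)v$. This may change the parity of the lattice, which does not affect Lemma~\ref{lem:boxes}. Define the \emph{columns} $C_i=[iv,(i+1)v]$.

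Let $\mathcal S$ be the event that all of the following hold.
\begin{enumerate}
\item[(S1)] An open path in $[-(2K+1)v,-v]$ joins $A$ to time $n$.
\item[(S2)] Each of $C_{-2K-1},\dots,C_M$ is crossed vertically during $[0,Tn]$. Moreover, $C_0$ and $C_M$ are crossed vertically during $[0,(T+3)n]$.
\item[(S3)] The union of any three consecutive columns among $C_{-2K-1},\dots,C_M$ is crossed from left to right during $[kn,(k+1)n]$, for each $0\le k<T$.
\item[(S4)] None of $C_{-2K-2}$, $C_{M+1}$, $C_{M+2}$ is crossed horizontally during $[0,(T+3)n]$.
\item[(S5)] None of $C_1,\dots,C_{M-1}$ is crossed horizontally during $[Tn,(T+3)n]$, and their union is not crossed vertically during $[Tn,(T+1)n]$.
\end{enumerate}
On $\mathcal S$, fix a vertical crossing $\Gamma_i$ of each column $C_i$ in (S2), taking the longer crossings for $i=0$ and $i=M$.

\begin{lemma}\label{lem:split}
If $A$ is $n$-thick, then $\p_p[\mathcal S]\ge c_2$ for an absolute constant $c_2>0$. On $\mathcal S$, whether or not $A$ is thick, the following holds for all $t\in[(T+1)n,(T+3)n]$. The set $\xi_t^A$ contains the positions of $\Gamma_0$ and $\Gamma_M$ at time $t$, and
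\begin{equation}\label{eq:empty}
\xi^A_t\cap\big([2v,(M-1)v]\cup[(M+2)v,\infty)\big)=\emptyset.
\end{equation}
\end{lemma}

\begin{proof}
Conditions (S1)--(S3) are increasing, conditions (S4)--(S5) are decreasing, and the two groups depend on disjoint sets of edges. The lower bound follows from \eqref{eq:local}, Lemma~\ref{lem:boxes} and the Harris--FKG inequality within each group.

Let $\gamma$ be a path as in (S1). If $\gamma$ visits both sides of a column $C_i$, then it meets $\Gamma_i$. Otherwise it stays in some $C_i\cup C_{i+1}$ with $-2K-1\le i\le-2$. In that case the crossing of $C_i\cup C_{i+1}\cup C_{i+2}$ during $[0,n]$ meets $\gamma$ and then $\Gamma_{i+2}$. In both cases, $A$ is connected by time $n$ to a path $\Gamma_{i'}$ with $i'\le0$.

In each later interval $[kn,(k+1)n]$, condition (S3) provides an open path from every $\Gamma_i$, $i<M$, to $\Gamma_{i+1}$. Since $T\ge M+2K+2$, the set $A$ is connected to both $\Gamma_0$ and $\Gamma_M$ by time $Tn$.

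No path from $A$ reaches $(M+2)v$, because $C_{M+1}$ is not crossed. Finally, consider an open path from time $0$ that is in $[2v,(M-1)v]$ at time $t$. It crosses neither $C_1$ nor $C_{M-1}$ during $[Tn,t]$, so it stays in $[v,Mv]$ during that interval. This contradicts the second part of (S5).
\end{proof}

\subsection{Gaps and islands}\label{sec:patterns}

By Lemma~\ref{lem:widths}(c), we can fix an integer $L\ge\max(\Lambda,10/c_2)$ such that $v_{Ln}\ge\Lambda v_n$ for all even $n\ge n_0$. For $j\ge0$, put
\[
\ell_j=n_0L^j,\qquad I_j=[10v_{\ell_j},30v_{\ell_j}].
\]
The intervals $I_j$ are pairwise disjoint. For a finite set $\sigma$ of indices $j$, we define two properties of a non-empty set $S\subset\Z$ that is bounded above.
\begin{itemize}
\item $\Gap(\sigma)$: for each $j\in\sigma$, the set $S$ has no depth in $[5v_{\ell_j},30v_{\ell_j}]$.
\item $\Isl(\sigma)$: there is a \emph{marked point} $z\in S$ such that the set $\{u>0:z+u\in S\}$ is contained in $\bigcup_{j\in\sigma}I_j$ and meets every $I_j$ with $j\in\sigma$.
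\end{itemize}
The second property says that the part of $S$ to the right of $z$ consists of one island at each scale in $\sigma$. The first provides gaps into which these islands fit. Both hold trivially when $\sigma=\emptyset$.

We will produce each property at a constant cost per element of $\sigma$, with no cost for the scales outside $\sigma$. To combine different scales, we need a local formulation.

Let $\sigma\ne\emptyset$, $n=\ell_{\max\sigma}$ and $\rho=\max A$. Set
\[
W=[\rho-\Lambda v_n,\rho+\Lambda v_n],\qquad B=W\times[0,\Lambda n].
\]
We say that $\omega$ \emph{guarantees} one of the two properties from $A$ at time $s$ if the following holds. For every $A'$ that agrees with $A$ on $[\rho-\Lambda v_n,\infty)$ and every $\omega'$ that agrees with $\omega$ in $B$, the set $\xi_s^{A'}(\omega')$ has the property, its maximum lies in $W$, and, in the case of $\Isl(\sigma)$, it has a marked point in $W$. This event depends only on the edges in $B$.

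\begin{lemma}\label{lem:patterns}
Put $c_3=c_2/(8\Lambda)$. Let $\sigma\ne\emptyset$ and $n=\ell_{\max\sigma}$. Suppose that $(n,p)$ is admissible and that $A$ is $n$-thick. For each of the properties $\Gap(\sigma)$ and $\Isl(\sigma)$,
\[
\sum_{0\le s<\Lambda n}\p_p[\omega\text{ guarantees the property from $A$ at time }s]\ge c_3^{|\sigma|}\,n.
\]
\end{lemma}

\begin{proof}
We argue by induction on $|\sigma|$. Let $j=\max\sigma$. Use the coordinates and the event $\mathcal S$ of Section~\ref{sec:split}, with $M=40$ in the gap case and $M=20$ in the island case. All boxes in the definition of $\mathcal S$ lie in $B$, and $[-v,43v]\subset W$. Put $t_0=(T+1)n$ and
\[
A_t=\begin{cases}\xi_t^A&\text{in the gap case},\\ \xi_t^A\cap(-\infty,2v)&\text{in the island case}.\end{cases}
\]
By Lemma~\ref{lem:split}, on $\mathcal S$ and for $t\in[t_0,t_0+2n]$,
\begin{equation}\label{eq:position}
\max A_t\in\begin{cases}[40v,42v)&\text{in the gap case},\\ [0,2v)&\text{in the island case}.\end{cases}
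\end{equation}

\medskip\noindent\emph{A single scale.}
Let $\sigma=\{j\}$ and $t\in[t_0,t_0+n)$, and suppose that $\mathcal S$ occurs. In the gap case, \eqref{eq:empty} and \eqref{eq:position} exclude all depths in $[3v,38v]$. In the island case, take $z=\max A_t$. The points to the right of $z$ form a non-empty set, and their distances from $z$ lie in $[17v,22v]\subset I_j$.

The event $\mathcal S$ also occurs for every pair $(A',\omega')$ in the definition of a guarantee. So it guarantees the property at each of these $n$ times, and the sum is at least $c_2n$.

\medskip\noindent\emph{The induction step.}
Suppose that $\sigma'=\sigma\setminus\{j\}$ is non-empty. Put $n'=\ell_{\max\sigma'}$, $v'=v_{n'}$ and $q=n/n'$. By the choice of $L$,
\[
\Lambda n'\le n,\qquad\Lambda v'\le v,\qquad q\ge10/c_2.
\]
Let $\mathcal T=\{t_0+in':0\le i<q\}$. For $t\in\mathcal T$ and $0\le s<\Lambda n'$, we define three events.
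\begin{itemize}
\item $\mathcal P_t$: neither $C_{-2K-2}$ nor $C_{M+1}$ is crossed horizontally during $[0,t]$, both \eqref{eq:empty} and \eqref{eq:position} hold at time $t$, and $A_t$ is $n'$-thick.
\item $\mathcal O_t$: in the gap case, neither $C_2$ nor $C_{38}$ is crossed horizontally during $[t,t+\Lambda n']$. In the island case, neither $C_{18}$ nor $C_{22}$ is crossed horizontally during that interval, and an open path in $C_{20}$ joins $\xi^A_t\times\{t\}$ to time $t+\Lambda n'$.
\item $\mathcal G_{t,s}$: the configuration after time $t$ guarantees the property for $\sigma'$, from $A_t\times\{t\}$, at time $t+s$.
\end{itemize}
On $\mathcal P_t$, the box that determines $\mathcal G_{t,s}$ is contained in $B$. Its horizontal range lies in $[39v,43v]$ in the gap case, and in $[-v,3v]$ in the island case.

We claim that $\mathcal P_t\cap\mathcal O_t\cap\mathcal G_{t,s}$ guarantees the property for $\sigma$ from $A$ at time $t+s$. Let $(A',\omega')$ be as in the definition. In both $\omega$ and $\omega'$, the columns $C_{-2K-2}$ and $C_{M+1}$ are not crossed horizontally up to time $t$. Hence an open path from $A$ or $A'$ that is in $[-(2K+1)v,\infty)$ at time $t$ has stayed in $B$. It follows that $\xi_t^{A'}(\omega')$ and $\xi_t^A(\omega)$ agree on this half-line. We may thus apply $\mathcal O_t$ and $\mathcal G_{t,s}$ to the evolution of $\xi_t^{A'}(\omega')$ in $\omega'$. Write $S=\xi_{t+s}^{A'}(\omega')$.
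\begin{itemize}
\item In the gap case, $\mathcal G_{t,s}$ shows that $S$ satisfies $\Gap(\sigma')$ and that $\max S\in[39v,43v]$. By \eqref{eq:empty} and $\mathcal O_t$, the set $S$ avoids $[3v,38v]$. So it has no depth in $[5v,36v]$, and it satisfies $\Gap(\sigma)$.
\item In the island case, $S$ is the union of two parts: the descendants of the points that were to the left of $2v$ at time $t$, and the descendants of the other points. By $\mathcal G_{t,s}$, the first part satisfies $\Isl(\sigma')$, with its maximum and a marked point $z$ in $[-v,3v]$. By \eqref{eq:empty} and $\mathcal O_t$, the second part is a non-empty subset of $[18v,23v]$. Its distances from $z$ lie in $[15v,24v]\subset I_j$. So $S$ satisfies $\Isl(\sigma)$, with marked point $z$.
\end{itemize}
In both cases the required points lie in $W$, and the claim follows.

We now estimate the probabilities. The event $\mathcal P_t$ is determined by the rows before $t$. Given these rows, and on $\mathcal P_t$, the events $\mathcal O_t$ and $\mathcal G_{t,s}$ depend on disjoint sets of edges. The induction hypothesis, applied to the $n'$-thick set $A_t$, gives
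\begin{equation}\label{eq:inner}
\sum_{0\le s<\Lambda n'}\p_p[\mathcal P_t\cap\mathcal O_t\cap\mathcal G_{t,s}]\ge c_3^{|\sigma|-1}n'\,\p_p[\mathcal P_t\cap\mathcal O_t].
\end{equation}

On $\mathcal S$, no path from $A$ visits $[2v,(M-1)v]$ during $[t_0,t_0+n]$. During this interval, $A_t$ therefore coincides with the process restarted from $A_{t_0}$ at time $t_0$. By \eqref{eq:position}, its maximum drops by at most $2v$, and $2v\le a_1qv'$ by Lemma~\ref{lem:widths}(b).

Apply Lemma~\ref{lem:drift} to the restarted process, conditionally on the rows before $t_0$. With probability at least $c_2-5/q\ge c_2/2$, the event $\mathcal S$ occurs and $A_t$ is $n'$-thick for at least $q/4$ of the times $t\in\mathcal T$. At each such time, $\mathcal P_t$ and $\mathcal O_t$ both occur. Hence
\begin{equation}\label{eq:outer}
\sum_{t\in\mathcal T}\p_p[\mathcal P_t\cap\mathcal O_t]\ge\frac{c_2q}8.
\end{equation}

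All the times $t+s$ are less than $\Lambda n$, and each arises from at most $\Lambda$ pairs $(t,s)$. By the claim, \eqref{eq:inner} and \eqref{eq:outer}, the sum in the lemma is at least
\[
\frac1\Lambda\cdot\frac{c_2q}8\cdot c_3^{|\sigma|-1}n'=c_3^{|\sigma|}n.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:main}}\label{sec:main}

Let $(n,p)$ be admissible and $N\ge2\Lambda n$. Let $J$ be the largest integer with $\ell_J\le n$. We first show that, for every $\sigma\subset\{0,\dots,J\}$ and each of the two properties,
\begin{equation}\label{eq:frequency}
\frac1N\sum_{0\le t<N}\p_p[\xi_t\text{ has the property for }\sigma]\ge\frac{c_3^{|\sigma|}}{64\Lambda}.
\end{equation}
This is trivial for $\sigma=\emptyset$. Otherwise, put $\ell=\ell_{\max\sigma}$ and $q=\lfloor N/(2\ell)\rfloor$. Then $q\ge\Lambda\ge20$ and $q\ell\ge N/4$.

By Lemma~\ref{lem:widths}(a), the positive part of $r_{q\ell}$ has mean at most $a_0qv_\ell$. Since $\E_p[r_{q\ell}]\ge0$, the same is true of its negative part. As $a_1\ge2a_0$, Markov's inequality gives
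\[
\p_p[r_{q\ell}\ge-a_1qv_\ell]\ge\tfrac12.
\]
By Lemma~\ref{lem:drift}, the expected number of $i<q$ for which $\xi_{i\ell}$ is $\ell$-thick is at least $\frac q4(\frac12-\frac5q)\ge\frac q{16}$. Apply Lemma~\ref{lem:patterns} from each such time, using the Markov property. The times $i\ell+s$ with $s<\Lambda\ell$ are less than $N$, and each arises at most $\Lambda$ times. The sum in \eqref{eq:frequency} is therefore at least $q\ell c_3^{|\sigma|}/(16\Lambda)$, which proves \eqref{eq:frequency}.

We now fit the two copies together. Every depth of $\xi_s^+$ has the form $u$ or $u+2$, where $u$ is $0$ or a depth of $\xi_s$. So if $\xi_s$ satisfies $\Gap(\sigma)$, then $\xi_s^+$ has no depth in $\bigcup_{j\in\sigma}I_j$. If in addition $\xi'_t$ satisfies $\Isl(\sigma)$, then its marked point is counted in $D(\xi_s^+,\xi'_t)$.

A marked point determines $\sigma$, because the intervals $I_j$ are disjoint. Different sets $\sigma$ thus contribute different points, and by independence
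\[
d_p(s,t)\ge\sum_{\sigma\subset\{0,\dots,J\}}\p_p[\xi_s\text{ satisfies }\Gap(\sigma)]\;\p_p[\xi_t\text{ satisfies }\Isl(\sigma)].
\]
Averaging over $s$ and $t$ and using \eqref{eq:frequency}, we obtain
\[
\frac1{N^2}\sum_{0\le s,t<N}d_p(s,t)\ge\frac1{(64\Lambda)^2}\sum_{\sigma\subset\{0,\dots,J\}}c_3^{2|\sigma|}=\frac{(1+c_3^2)^{J+1}}{(64\Lambda)^2}.
\]
Since $L^{J+1}>n/n_0$, the lemma holds with $\kappa=\log(1+c_3^2)/\log L$.\qed

\appendix

\section{Appendix: Consequences of the box-crossing property}\label{app}

The gluing arguments below are standard, and similar ones appear in \cite{DTT}. We include them because we need them for all integer translates of a box, and slightly above $p_c$.

\begin{proof}[Proof of Lemma~\ref{lem:boxes}]
Put $m=n/2$ and $v=w_m$. Call a box with integer corners \emph{tall} if it has width $v$ and height $3m-1$, and \emph{wide} if it has width $3v$ and height $m+1$. A tall box is contained in an $\LL$-translate of $[0,v]\times[0,3m]$. A wide box contains an $\LL$-translate of $[0,3v]\times[0,m]$.

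By \eqref{eq:bcp}, reflection symmetry and the Harris--FKG inequality, each of the following events has probability bounded below at $p_c$:
\begin{itemize}
\item a given tall box is crossed vertically;
\item a given tall box is not crossed horizontally;
\item a given wide box is crossed horizontally in a prescribed direction;
\item a given wide box is not crossed vertically.
\end{itemize}
These bounds persist, with a smaller constant, for admissible $p$. Indeed, $H(3v,m)>0$ forces $v\le n$, so each event involves $k=O(n^2)$ edges. For any event $\mathcal A$ depending on $k$ edges, the Cauchy--Schwarz inequality applied to the likelihood ratio gives
\[
\p_{p_c}[\mathcal A]^2\le\p_p[\mathcal A]\Big(1+\frac{(p-p_c)^2}{p(1-p)}\Big)^k.
\]
The last factor is bounded because $p-p_c\le1/n$.

Item 3 is now immediate. For items 1 and 2, cover $[a,a+v]\times[s,s+\lambda n]$ by $O(\lambda)$ tall boxes, with consecutive ones overlapping in a box of height $m+1$. If every tall box is crossed vertically and every overlap is crossed horizontally in both directions, then the crossings can be joined into a vertical crossing. On the other hand, a horizontal crossing either lies in one of the tall boxes or crosses an overlap vertically. Items 1 and 2 follow from the Harris--FKG inequality.

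For item 4, divide $[a,a+\lambda v]$ into columns of width $v$. A vertical crossing either crosses a column horizontally or stays within two adjacent columns. We conclude by item 2, the bound for wide boxes and the Harris--FKG inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:widths}]
Write $v=v_n$.

(a) If $Y_n(a,s)\ge kv$, then $k$ adjacent columns of width $v$ are crossed horizontally. By independence, this has probability at most $(1-c(1))^k$.

(b) Work at $p_c$. Set $x_0=0$ and $x_{i+1}=x_i+Y_n(x_i,in)$. By induction on $i$, an open path that starts in $\{0\}\times[0,qn]$ does not go to the right of $x_i$ up to time $in$. By \eqref{eq:bcp}, $x_q\ge3v_{qn}$ with probability at least $c_1$. Hence $3c_1v_{qn}\le\E[x_q]\le a_0qv$. We may take $a_1=a_0/c_1$, which is at least $2a_0$ because $c_1\le1/2$.

(c) We may assume that $\lambda$ is an integer. At $p_c$, the interval $[0,v_{Ln}]$ is crossed vertically during $[0,Ln]$ with probability at least $c_1$. If $v_{Ln}<\lambda v$, this probability is at most $(1-c(\lambda))^L$ by Lemma~\ref{lem:boxes}. This is impossible for large $L$.

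(d) Let $k\le\lambda n$, with $\lambda$ an integer, and put $C_i=[iv,(i+1)v]$. If $r_k\ge iv$, then $C_0,\dots,C_{i-1}$ are all crossed horizontally during $[0,\lambda n]$. If $r_k<-iv$, then none of $C_{-i},\dots,C_{-1}$ is crossed vertically during that interval. Each of these events has probability at most $(1-c(\lambda))^i$, which gives the upper bound.

Now let $k\in\{n,n+1\}$. A vertical crossing of $C_{-1}$ during $[0,2n]$ forces $r_k\ge-v$. On the other hand, $r_k<-2v$ if neither $C_{-3}$ nor $C_0$ is crossed horizontally during $[0,2n]$ and $[-3v,v]$ is not crossed vertically during $[0,n]$. Both situations have probability bounded below, so $\Var_{p_c}(r_k)\gtrsim v^2$.
\end{proof}

\end{document}
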